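\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\setlist[enumerate]{label=(\arabic*),ref=\arabic*}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Specm}{Specm}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

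\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title{Zhu Algebras and Associated Varieties of Quasi-lisse and Affine Vertex Operator Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a finitely strongly generated vertex operator algebra with Zhu algebra $A(V)$ and associated variety $X_V$. Arakawa conjectured that
\[
\Specm \gr A(V)=X_V
\]
when $V$ is simple. We prove this equality, without assuming simplicity, for all quasi-lisse vertex operator algebras and for all affine vertex operator algebras of noncritical level. As a consequence, a quasi-lisse vertex operator algebra is $C_2$-cofinite if and only if its Zhu algebra is finite-dimensional. In particular, rationality implies $C_2$-cofiniteness for quasi-lisse vertex operator algebras of CFT type. We also show that the associated variety of a noncritical affine vertex operator algebra is a union of Jordan classes. The proofs attach to a point of $X_V$ an ungraded weak submodule of the regular representation and turn its dual into a new graded vertex algebra.
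\end{abstract}

\tableofcontents

\section{Introduction}

Let $V$ be a finitely strongly generated vertex operator algebra. Zhu \cite{Zhu96} attached two algebras to $V$. The associative algebra $A(V)$ classifies the irreducible $\NN$-gradable modules. The Poisson algebra $R_V=V/C_2(V)$ defines the \emph{associated variety} $X_V=\Specm R_V$. The weight filtration of $A(V)$ gives a surjection $R_V\to\gr A(V)$ \cite{DSK06,ALY14}, and therefore a closed embedding
\begin{equation}\label{eq:inclusion}
\Var A(V):=\Specm\gr A(V)\ \subseteq\ X_V.
\end{equation}
The surjection can have a large kernel. For the $E_8$ lattice vertex operator algebra, $\dim R_V=4124$ while $\dim A(V)=1$ \cite{GG09}. Nevertheless, Arakawa conjectured in \cite{Ara15} that \eqref{eq:inclusion} is an equality when $V$ is simple and of CFT type. For such $V$, this would imply the conjecture that rational vertex operator algebras are $C_2$-cofinite and regular \cite{Zhu96,DLM97}.

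Equality is clear if $V$ is $C_2$-cofinite of CFT type. It is known for freely generated vertex algebras \cite{DSK06}, for simple affine vertex operator algebras of admissible level \cite{Ara15}, and for several families of nonadmissible level \cite{AM17,AM18}. These cases rest on an explicit knowledge of relations or of modules. For recent work on the $C_2$-cofiniteness of rational vertex operator algebras generated in low weights, see \cite{SY26}. The difficulty in general is one of existence: from a point of $X_V$ alone, one has to produce lowest weight modules.

Recall that $V$ is \emph{quasi-lisse} if $X_V$ has finitely many symplectic leaves \cite{AK18}. The first theorem proves Arakawa's conjecture for this class.

\begin{mainthm}\label{thm:ql}
If $V$ is a quasi-lisse vertex operator algebra, then $\Var A(V)=X_V$. In particular, the Gelfand--Kirillov dimension of $A(V)$ is $\dim X_V$.
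\end{mainthm}

For the vertex algebras of four-dimensional superconformal field theories, $X_V$ is expected to be the Higgs branch \cite{BR18}, and the Zhu algebra is expected to give a quantization of it \cite{DW22}. Theorem~\ref{thm:ql} shows that $A(V)$ quantizes $R_V$ up to nilpotents for every purely even quasi-lisse $V$. It also has the following consequence.

\begin{mainthm}\label{thm:rational}
For a quasi-lisse vertex operator algebra $V$ of CFT type, the following are equivalent:
\begin{enumerate}
\item $V$ is $C_2$-cofinite;
\item $A(V)$ is finite-dimensional;
\item every irreducible $\NN$-gradable $V$-module is ordinary.
\end{enumerate}
In particular, if $V$ is rational, then it is $C_2$-cofinite and regular.
\end{mainthm}

Affine vertex operator algebras need not be quasi-lisse, but the method covers them too. Let $\fg$ be a simple Lie algebra with dual Coxeter number $h^\vee$, and let $V^k(\fg)$ be the universal affine vertex algebra of level $k$.

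\begin{mainthm}\label{thm:affine}
Let $k\neq-h^\vee$, and let $V$ be a nonzero quotient of $V^k(\fg)$. Then $X_V$ is a union of Jordan classes of $\fg$, and $\Var A(V)=X_V$.
\end{mainthm}

\begin{center}
$\ast\qquad\ast\qquad\ast$
\end{center}

Our setting is related to the work of Gao and Yang \cite{GY26}. They gather the values of all intertwining operators with a fixed target, for arbitrary weak modules as inputs, into one weak module. They then compare it with Li's regular representation $\mathfrak{D}_\xi(V)\subseteq V^*$ \cite{Li02} on the part where the grading operators act locally finitely. Our construction can also be described in terms of the regular representation, with no grading assumed. We do not need their theorems.

The space $A(V)^*\subseteq\mathfrak{D}_\xi(V)$ collects the matrix coefficients of all lowest weight spaces. A point $\lambda\in X_V$ is also a functional on $V$, and it lies in a weak submodule
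\[
\mathcal{R}_\lambda(V)\subseteq\mathfrak{D}_\xi(V)
\]
on which $L(0)$ is not locally finite when $\lambda\ne0$. The full dual of $\mathcal{R}_\lambda(V)$ is a completion $\wh V$ of $V$. At suitable points we correct $L(0)$ by inner derivations so that it fixes $\lambda$. The corrected operator grades $\mathcal{R}_\lambda(V)$, and the graded dual is a new vertex algebra $U_\lambda\subseteq\wh V$. We show that $A(U_\lambda)=0$ if $\lambda\notin\Var A(V)$, and that this is incompatible with the existence of the trace functions of $U_\lambda$.

The correction is possible when the directions of $X_V$ transverse to the symplectic leaf of $\lambda$ are accounted for by free bosons in $\wh V$. We call such $\lambda$ a \emph{Heisenberg point} (Definition~\ref{def:heis}). The condition is empty on an open leaf. The three theorems above follow from one local statement.

\begin{mainthm}\label{thm:local}
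For every finitely strongly generated vertex operator algebra $V$, all Heisenberg points of $X_V$ belong to $\Var A(V)$.
\end{mainthm}

We do not show that Heisenberg points are dense for every simple $V$. Thus this paper settles neither Arakawa's conjecture nor the $C_2$-cofiniteness of rational vertex operator algebras in full generality.

Several steps adapt known ideas. Completing at a point and passing to finite vectors for a modified grading is modeled on Losev's treatment of finite $W$-algebras \cite{Los10}. The algebra $U_\lambda$ is a formal counterpart of the free field realizations proposed in \cite{BMR19}. The use of a modular transformation to prove that twisted modules exist is due to Dong, Li and Mason \cite{DLM00}; see also \cite{vE13}. Elliptic coinvariants of a quasi-lisse $V$ itself, and their degenerations, are studied in \cite{AK18,SYZ26}. Here the weights of $U_\lambda$ may be complex and its grading operator may have Jordan blocks, so we prove the required nonvanishing statement from the beginning.

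Section~\ref{sec:prelim} fixes the form of the Zhu algebra that we use. Section~\ref{sec:construction} constructs $U_\lambda$, and Section~\ref{sec:trace} proves the nonvanishing statement and Theorem~\ref{thm:local}. Theorems~\ref{thm:ql} and~\ref{thm:rational} are deduced in Section~\ref{sec:ql}, and Theorem~\ref{thm:affine} in Section~\ref{sec:affine}.

\subsection*{Conventions}

Vertex algebras are complex and purely even. We write $Y(a,x)=\sum_n a_{(n)}x^{-n-1}$, and $T$ is the translation operator. From now on a \textbf{vertex operator algebra} is a finitely strongly generated conformal vertex algebra $V=\bigoplus_{n\in\frac12\NN}V_n$ with $V_0=\CC\one$ and conformal vector $\omega$. It is of \textbf{CFT type} if all weights are integers. Varieties are reduced. For subspaces $B$ and $B'$, the symbol $B_{(n)}B'$ denotes the span of the products $b_{(n)}b'$.

\subsection*{Notation}

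\begin{itemize}
\item $U_\alpha$, $U_{\le d}$, $Y[a,z]$: weight spaces and cylinder vertex operators (Section~\ref{sec:ham}).
\item $\circ$, $\bullet$, $O(U)$, $A(U)$: Zhu's operations in the cylinder coordinate (Section~\ref{sec:zhu}).
\item $F^k$, $\mathcal{R}_\lambda(V)$, $\wh V$: the filtration, weak module and completion at $\lambda$ (Section~\ref{sec:completion}).
\item $\ft$, $K$: the cotangent space of $X_V$ at $\lambda$ and the kernel of its Poisson form (Section~\ref{sec:newham}).
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Hamiltonians and the cylinder coordinate}\label{sec:ham}

\begin{definition}
A \textbf{Hamiltonian} of a vertex algebra $U$ is an operator $D$ such that
\begin{equation}\label{eq:ham}
D(a_{(n)}b)=(Da)_{(n)}b+a_{(n)}Db-(n+1)a_{(n)}b\qquad(a,b\in U,\ n\in\ZZ).
\end{equation}
It is \textbf{inner} if $D=w_{(1)}$ for some $w\in U$ with $w_{(0)}=T$. It is \textbf{restricted} if $U$ is the direct sum of the generalized eigenspaces $U_\alpha$, $\alpha\in\CC$, and if
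\[
U_{\le d}=\bigoplus_{\re\alpha\le d}U_\alpha
\]
is finite-dimensional for every $d\in\RR$.
\end{definition}

By the commutator formula, $w_{(1)}$ is a Hamiltonian whenever $w_{(0)}=T$. If $D$ is restricted, then $(U_\alpha)_{(n)}U_\beta\subseteq U_{\alpha+\beta-n-1}$. If it is also inner, we may therefore replace $w$ by its component in $U_2$. For restricted $D$, put
\[
Y[a,z]=Y(e^{zD}a,e^z-1).
\]
The next lemma is due to Zhu \cite{Zhu96} when $w$ is a conformal vector.

\begin{lemma}\label{lem:phi}
Let $D$ be a restricted inner Hamiltonian of $U$. There is an operator $\Phi=1+\sum_{j\ge1}\Phi_j$, where $\Phi_j$ lowers weights by $j$, such that
\[
\Phi\,Y[a,z]b=Y(\Phi a,z)\Phi b\qquad(a,b\in U).
\]
\end{lemma}

\begin{proof}
Let $\mathfrak{a}_j$ be the span of the operators $b_{(n)}$ with $n\ge0$ and $b\in U_{n+1+j}$. These operators shift weights by $j$. We have $[\mathfrak{a}_i,\mathfrak{a}_j]\subseteq\mathfrak{a}_{i+j}$ and $D\in\mathfrak{a}_0$. Also $[T,\mathfrak{a}_j]=\mathfrak{a}_{j+1}$, because $[T,b_{(n)}]=-nb_{(n-1)}$.

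Given $j\ge1$ and $\eta\in\prod_{i\le1-j}\mathfrak{a}_i$, choose $\xi_j\in\mathfrak{a}_{-j}$ such that $[T,\xi_j]$ is the component of $\eta$ in $\mathfrak{a}_{1-j}$. Then
\[
e^{\xi_j}(T+\eta)e^{-\xi_j}\in T+\prod_{i\le-j}\mathfrak{a}_i .
\]
Starting from $\eta=D$, we obtain $\Phi=\cdots e^{\xi_2}e^{\xi_1}$ with $\Phi(T+D)=T\Phi$. All these sums and products are finite on each vector.

For $\xi\in\mathfrak{a}_j$, the expression $e^{-xT}\xi e^{xT}$ is a polynomial in $x$, and the commutator formula reads $[\xi,Y(c,x)]=Y(e^{-xT}\xi e^{xT}c,x)$. Hence
\begin{equation}\label{eq:conj}
\Phi\,Y(c,x)b=Y(e^{-xT}\Phi e^{xT}c,x)\Phi b .
\end{equation}
Each weight component of the right side converges $x$-adically, since $\Phi_j$ contributes only powers $x^{i}$ with $i-j$ bounded.

Now put $x=e^z-1$ and $c=e^{zD}a$. The relation $[D,T]=T$ gives $e^{xT}e^{zD}=e^{z(T+D)}$, so that
\[
e^{-xT}\Phi e^{xT}e^{zD}a=e^{(z-x)T}\Phi a .
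\]
Since $z-x$ is divisible by $z^2$, Taylor's formula applies to each weight component and gives $Y(e^{(z-x)T}\Phi a,x)=Y(\Phi a,z)$. Substituting in \eqref{eq:conj} proves the lemma.
\end{proof}

\subsection{The \texorpdfstring{$C_2$}{C2}-algebra and the Zhu algebra}\label{sec:zhu}

For a vertex algebra $U$, let $C_2(U)=U_{(-2)}U$. The quotient $R_U=U/C_2(U)$ is a Poisson algebra with product $a_{(-1)}b$ and bracket $a_{(0)}b$. Following Huang \cite[Section~6]{Hua05}, set
\[
\kappa(z)=\frac{e^z}{(e^z-1)^2},\qquad
a\circ b=\Res_z\kappa(z)Y(a,z)b,\qquad
a\bullet b=\Res_z\frac{e^z}{e^z-1}Y(a,z)b .
\]
Let $O(U)$ be the span of the elements $a\circ b$, and let $A(U)=U/O(U)$. These definitions use no grading.

\begin{lemma}\label{lem:ideal}
Every vertex algebra $U$ satisfies $O(U)\bullet U\subseteq O(U)$.
\end{lemma}

\begin{proof}
Let $\mathcal{K}$ be the space of rational functions of $e^z$ that have no pole outside $e^z=1$ and vanish at $e^z=0,\infty$. It is spanned by the derivatives $\kappa^{(j)}$, $j\ge0$, and
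\[
\Res_z\kappa^{(j)}(z)Y(a,z)b=(-1)^j(T^ja)\circ b\in O(U).
\]
Put $G=\kappa(z-y)e^y/(e^y-1)$. By the Jacobi identity,
\[
(a\circ b)\bullet v=\Res_z\Res_y G\,Y(a,z)Y(b,y)v-\Res_y\Res_z G\,Y(b,y)Y(a,z)v .
\]
Here $G$ is expanded in powers of $y$ in the first term and in powers of $z$ in the second. In both expansions the coefficients lie in $\mathcal{K}$ as functions of the other variable. Both terms are therefore in $O(U)$.
\end{proof}

Let $V$ be a vertex operator algebra and $D=L(0)$. Replacing $Y(a,z)$ by $Y[a,z]$ turns $a\circ b$ and $a\bullet b$ into Zhu's expressions $\Res_x(1+x)^{\wt a}x^{-j}Y(a,x)b$, for $j=2$ and $j=1$ respectively. By Lemma~\ref{lem:phi}, $(A(V),\bullet)$ is thus Zhu's algebra if $V$ is of CFT type. If half-integer weights occur, it is the $L(0)$-twisted (Ramond) Zhu algebra of \cite{DSK06}.

Filter $A(V)$ by the images of the spaces $V_{\le n}$. The identification $\Phi$ respects this filtration and is the identity on leading terms. Up to terms of lower weight, $a\circ b=a_{(-2)}b$ and $a\bullet b=a_{(-1)}b$. This gives the graded surjection $R_V\to\gr A(V)$.

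We regard $\lambda\in X_V$ as a functional on $V$. Then $\lambda\notin\Var A(V)$ exactly when, for some $n$, there are $f\in V_n$ and $f'\in V_{<n}$ with
\begin{equation}\label{eq:outside}
\lambda(f)=1,\qquad f+f'\in O(V).
\end{equation}

\section{Constructing \texorpdfstring{$U_\lambda$}{U} from the Regular Representation}\label{sec:construction}

\subsection{The completion at a point}\label{sec:completion}

In this subsection $V$ may be any vertex algebra for which $R_V$ is finitely generated. Fix $\lambda\in X_V$. Let $\fm_\lambda\subset R_V$ be its maximal ideal and $\fm\subset V$ the preimage of $\fm_\lambda$. Choose an integer $\ell\ge3$ such that the $\ell$-th power of the nilradical of $R_V$ is zero.

For $u\in\fm$ and $n\in\ZZ$, give the mode $u_{(n)}$ the \textbf{order} $1-\ell(n+1)$. A \textbf{word} is an expression $u^1_{(n_1)}\cdots u^r_{(n_r)}\one$ with $r\ge0$ and $u^i\in\fm$. Its order is the sum of the orders of its modes. Let $F^k$ be the span of the words of order at least $k$.

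\begin{lemma}\label{lem:filtration}
The filtration $F$ has the following properties.
\begin{enumerate}
\item $F^k$ is spanned by the words of order at least $k$ with all $n_i<0$. Moreover $F^k=V$ for $k\le0$, $F^1=\fm$ and $C_2(V)\subseteq F^{\ell+1}$. For $k\ge0$, the image of $F^k$ in $R_V$ is $\fm_\lambda^k$.
\item $(F^p)_{(n)}F^q\subseteq F^{p+q-\ell(n+1)}$ for all $p,q,n\in\ZZ$.
\item $\gr_FV$ is a commutative differential algebra generated by $F^1/F^2=\fm_\lambda/\fm_\lambda^2$. In particular, each $V/F^k$ is finite-dimensional.
\item Let $\fn\subseteq F^1/F^2$ be the image of the nilradical of $R_V$. Then $y^\ell=0$ in $\gr_FV$ for all $y\in\fn$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $u,v\in\fm$, consider the formula
\[
[u_{(m)},v_{(n)}]=\sum_{i\ge0}\binom mi(u_{(i)}v)_{(m+n-i)},
\]
and split $u_{(i)}v$ according to $V=\CC\one\oplus\fm$. The part in $\fm$ gives a mode whose order exceeds that of $u_{(m)}v_{(n)}$ by $\ell(i+1)-1$. The scalar part contributes only if $m+n-i=-1$, and then $u_{(m)}v_{(n)}$ has order $2-\ell(i+1)<0$. Thus a commutator replaces a word by shorter words of larger order. Moving the nonnegative modes to the right and using induction on length proves the first assertion. The others follow from it, since negative modes have positive order and $u_{(-2)}$ has order $\ell+1$.

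(2) Use induction on the length of the first word, with the formula
\[
(u_{(m)}w)_{(n)}=\sum_{i\ge0}(-1)^i\binom mi\Big(u_{(m-i)}w_{(n+i)}-(-1)^mw_{(m+n-i)}u_{(i)}\Big).
\]

(3) By (2), $\gr_FV$ is a vertex algebra, and by (1) it is strongly generated in degree one. The nonnegative products of two elements of degree one have negative degree, so they vanish. Hence $\gr_FV$ is commutative.

(4) If $u\in\fm$ has nilpotent image in $R_V$, then $(u_{(-1)})^\ell\one\in C_2(V)\subseteq F^{\ell+1}$.
\end{proof}

Define
\[
\mathcal{R}_\lambda(V)=\bigcup_k\,(V/F^k)^*\subseteq V^*,\qquad
\wh V=\mathcal{R}_\lambda(V)^*=\varprojlim V/F^k ,
\]
and let $\wh F^k$ be the kernel of $\wh V\to V/F^k$. By Lemma~\ref{lem:filtration}(2), all products extend continuously to $\wh V$ and obey the same estimate. The commutator formula for $[a_{(m)},b_{(n)}]$ with $m\ge0$ has at most $m+1$ terms, so it remains valid in $\wh V$. The quotient of $\wh V$ by the closure of $C_2(V)$ is the $\fm_\lambda$-adic completion $\wh R$ of $R_V$.

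\begin{remark}
If $V$ is a vertex operator algebra of CFT type, Lemma~\ref{lem:filtration}(2) shows that the contragredient action on $V^*$ preserves $\mathcal{R}_\lambda(V)$ and is lower truncated on it. So $\mathcal{R}_\lambda(V)$ is a weak $V$-module inside $\mathfrak{D}_\xi(V)$. A point $\lambda$ other than the origin is nonzero on infinitely many weight spaces, so $L(0)$ is not locally finite on this module.
\end{remark}

\subsection{Heisenberg points and a new Hamiltonian}\label{sec:newham}

Let $V$ now be a vertex operator algebra. The cotangent space of $X_V$ at $\lambda$ is $\ft=(F^1/F^2)/\fn$. For $a\in\wh V$, let $da\in\ft$ be the class of $a-\lambda(a)\one$.

In characteristic zero, derivations preserve the nilradical. The nilradical of $\wh R$ is generated by that of $R_V$, because the completion of a reduced finitely generated $\CC$-algebra is reduced. Consequently, a derivation of $\wh R$ defines a tangent vector in $\ft^*$. If this vector is zero, the derivation acts on $F^1/F^2$, on $\fn$ and on $\ft$. In particular, there is a skew form on $\ft$ given by
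\[
\pi(da,db)=\lambda(a_{(0)}b).
\]
Let $K\subseteq\ft$ be its kernel, and put $e=\dim K$.

\begin{definition}\label{def:heis}
The point $\lambda$ is a \textbf{Heisenberg point} if there are $J^1,\dots,J^e\in\wh V$ such that $J^i_{(0)}=0$ on $\wh V$ for all $i$, and the matrix $\big(\lambda(J^i_{(1)}J^j)\big)$ is invertible.
\end{definition}

\begin{proposition}\label{prop:D}
Let $\lambda$ be a Heisenberg point. Then $dJ^1,\dots,dJ^e$ is a basis of $K$. Moreover, there is $w\in\wh V$ with $w_{(0)}=T$ such that $D=w_{(1)}$ satisfies:
\begin{enumerate}
\item $\lambda\circ D=0$, and $D$ preserves every $\wh F^k$;
\item $D$ acts as $\frac12$ on $\ft/K$ and as $1$ on $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $J^i_{(0)}=0$, the operator $J^i_{(1)}$ is a derivation of all products of $\wh V$. Let $\delta_i\in\ft^*$ be its tangent vector. The matrix $\big(\delta_i(dJ^j)\big)$ is invertible and $dJ^j\in K$. Hence the $dJ^j$ form a basis of $K$, and the $\delta_i$ restrict to a basis of $K^*$.

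We take $w=\omega-J+Tp$, with $J$ in the span of the $J^i$ and $p\in V$. For any such choice,
\[
w_{(0)}=T,\qquad D=L(0)-J_{(1)}-p_{(0)},
\]
and $D$ satisfies \eqref{eq:ham}. In particular, $D$ induces a derivation of $\wh R$.

Choose $J$ so that the tangent vector of $L(0)-J_{(1)}$ vanishes on $K$. This vector then equals $\pi(dp,-)$ for some $p$, and for this $p$ we have $\lambda\circ D=0$. So $D$ preserves $\wh F^1$. Applying \eqref{eq:ham} to words shows that it preserves every $\wh F^k$.

Apply $\lambda$ to \eqref{eq:ham} with $n=0$. This gives $\pi(Dx,y)+\pi(x,Dy)=\pi(x,y)$ for $x,y\in\ft$. Thus $D$ preserves $K$, and $D-\frac12$ induces an element of $\mathfrak{sp}(\ft/K)$. For $a,b\in\fm$, the derivation $(a_{(-1)}b)_{(0)}$ has zero tangent vector and acts on $\ft$ by
\[
x\longmapsto\pi(da,x)\,db+\pi(db,x)\,da .
\]
These maps span $\mathfrak{sp}(\ft/K)$. After adding a suitable element of $\fm_{(-1)}\fm$ to $p$, we therefore have $D=\frac12$ on $\ft/K$, and (1) still holds.

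It remains to compute $D$ on $K$. The commutator formula gives
\[
[J^i_{(1)},D]=(J^i_{(1)}w)_{(1)},\qquad
2J^i_{(1)}=[J^i_{(2)},T]=2(J^i_{(1)}w)_{(1)}+(J^i_{(2)}w)_{(0)} .
\]
Hence $[J^i_{(1)},D]=J^i_{(1)}-\frac12(J^i_{(2)}w)_{(0)}$. Apply this to $J^j$ and evaluate $\lambda$. Since $\lambda\circ D=0$ and $dJ^j\in K$, we get $\delta_i(D\,dJ^j)=\delta_i(dJ^j)$. The $\delta_i$ separate $K$, so $D=1$ on $K$.
\end{proof}

\subsection{The vertex algebra \texorpdfstring{$U_\lambda$}{U}}

Fix a Heisenberg point $\lambda$ and an operator $D$ as in Proposition~\ref{prop:D}. Let $U=U_\lambda$ be the span of the generalized eigenvectors of $D$ in $\wh V$. For any vertex algebra $U$ with a restricted Hamiltonian, we write
\begin{equation}\label{eq:S}
S=U_{1/2}\oplus\{u\in U_1\mid u_{(0)}=0\}.
\end{equation}
By \eqref{eq:ham}, this space is stable under $D$.

\begin{proposition}\label{prop:U}
The space $U=U_\lambda$ is a nonzero vertex algebra, $D$ is a restricted inner Hamiltonian of $U$, and $\wh V=\prod_\alpha U_\alpha$. The subspace $C_2(U)+S_{(-1)}U$ has finite codimension in $U$.
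\end{proposition}

\begin{proof}
The operator $D$ acts on $\gr_FV$ as a derivation with $[D,T]=T$. Choose a basis $\{y_j\}$ of $F^1/F^2$ that consists of generalized eigenvectors and contains a basis of $\fn$. The basis vectors outside $\fn$ have weight $\frac12$ or $1$. The algebra $\gr_FV$ is spanned by the monomials in $y_{j,i}=T^iy_j/i!$, and $y_{j,i}$ has weight $\wt y_j+i$.

We reduce this spanning set as in \cite{GN03}. If $y_j\in\fn$, then $(\sum_iy_{j,i}x^i)^\ell=0$ by Lemma~\ref{lem:filtration}(4). The coefficient of $x^{\ell i}$ expresses $y_{j,i}^\ell$ through monomials $y_{j,i_1}\cdots y_{j,i_\ell}$ with $\sum i_r=\ell i$ and $\sum i_r^2>\ell i^2$. Repeated substitution terminates in each degree. So it suffices to use the monomials in which every $y_{j,i}$ with $y_j\in\fn$ has exponent less than $\ell$. For each $d$, only finitely many of these have weight with real part at most $d$.

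Each $V/F^k$ is finite-dimensional, and taking a generalized eigenspace is exact. It follows that $U_\alpha$ is the generalized $\alpha$-eigenspace of $V/F^k$ for large $k$. Hence $U_{\le d}$ is finite-dimensional, $\wh V=\prod_\alpha U_\alpha$, and $\gr_FU=\gr_FV$. Also $\one\ne0$ in $U$, since $\lambda(\one)=1$.

By \eqref{eq:ham}, $(U_\alpha)_{(n)}U_\beta\subseteq U_{\alpha+\beta-n-1}$, so the products on $U$ are truncated. To check a component of the Jacobi identity on $U$, approximate its three arguments by elements of $V$ modulo $\wh F^k$. All its terms are double products with the same sum of mode indices. By Lemma~\ref{lem:filtration}(2), each term changes by an element of $\wh F^{k-C}$, where $C$ is independent of the term and of $k$. Letting $k\to\infty$ proves the identity. Comparing weights shows that the component of $w$ in $U_2$ has modes $T$ and $D$, so $D$ is inner.

The component of $J^i$ in $U_1$ lies in $S$ and has differential $dJ^i$. Thus $S\subseteq\wh F^1$ maps onto $\ft$. The quotient of $\gr_FV$ by the ideal generated by all derivatives and by the image of $S$ in $F^1/F^2$ is therefore generated by $\fn$. It vanishes in all degrees $k\ge k_0$, for some $k_0$. For such $k$,
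\[
U_\alpha\cap\wh F^k\subseteq C_2(U)+S_{(-1)}U+U_\alpha\cap\wh F^{k+1}.
\]
The filtration is finite on each $U_\alpha$, and all but finitely many $U_\alpha$ lie in $\wh F^{k_0}$. This proves the last assertion.
\end{proof}

\begin{proposition}\label{prop:transfer}
If the Heisenberg point $\lambda$ is not in $\Var A(V)$, then $A(U_\lambda)=0$.
\end{proposition}

\begin{proof}
The operations $\circ$ and $\bullet$ need not be continuous on $\wh V$, so we introduce a formal parameter $\hbar$. Write $\kappa(z)=\sum_{j\ge-2}\kappa_jz^j$ and $e^z/(e^z-1)=\sum_{j\ge-1}\beta_jz^j$. Define $\CC[[\hbar]]$-bilinear operations on $\wh V[[\hbar]]$ by
\[
a\circ_\hbar b=\sum_{j\ge-2}\kappa_j\hbar^{j+2}a_{(j)}b,\qquad
a\bullet_\hbar b=\sum_{j\ge-1}\beta_j\hbar^{j+1}a_{(j)}b .
\]

Take $f$ and $f'$ as in \eqref{eq:outside}, and write $f+f'=\sum_ia_i\circ b_i$ with $a_i,b_i\in V$ homogeneous for $L(0)$. We may discard all terms whose weights are not in $n+\ZZ$. For a large integer $m$, multiply the component of this identity in $V_r$ by $\hbar^{n+m-r}$. The result is
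\begin{equation}\label{eq:hbar}
\hbar^m(f+\hbar f'')=\sum_i\hbar^{m_i}\,a_i\circ_\hbar b_i,\qquad f''\in V[\hbar],\quad m_i\in\NN .
\end{equation}

Now give $U_\alpha\hbar^j$ the total weight $\alpha+j$. Each total weight space of $\wh V[[\hbar]]$ is a finite-dimensional subspace of $U[\hbar]$. The operations $\circ_\hbar$ and $\bullet_\hbar$ are homogeneous of degrees $1$ and $0$. Let $g$ be the component of $f+\hbar f''$ of total weight $0$. The component of \eqref{eq:hbar} of total weight $m$ involves only finitely many $D$-components of the $a_i$ and $b_i$. Setting $\hbar=1$ in it gives $g|_{\hbar=1}\in O(U)$.

Since $\lambda$ vanishes on $U_\alpha$ for $\alpha\ne0$, we have $g=\one+\nu$ with $\nu\in(U\cap\wh F^1)+\hbar U[\hbar]$. Extend the filtration $F$ to $U[\hbar]$ by giving $\hbar$ the order $\ell$. By Lemma~\ref{lem:filtration}(2), the operator $v\mapsto\nu\bullet_\hbar v$ raises the order. It preserves total weight, so it is locally nilpotent. Therefore $v\mapsto g\bullet_\hbar v$ is a bijection of $U[\hbar]$. Setting $\hbar=1$ and applying Lemma~\ref{lem:ideal}, we get $U=g|_{\hbar=1}\bullet U\subseteq O(U)$.
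\end{proof}

\section{Nonvanishing of the Zhu Algebra: Traces and Poisson Summation}\label{sec:trace}

If the weights of $U$ are not integers, the vacuum module gives no functional on $A(U)$. We use its trace functions instead.

\begin{theorem}\label{thm:nonzero}
Let $U$ be a nonzero vertex algebra with a restricted inner Hamiltonian $D$, and define $S$ by \eqref{eq:S}. If $C_2(U)+S_{(-1)}U$ has finite codimension in $U$, then $A(U)\ne0$.
\end{theorem}

\subsection{Formal trace identities}

Let $\Lambda$ be the ring of formal series $\sum_{\alpha\in\CC}p_\alpha(t)q^\alpha$ with $p_\alpha\in\CC[t]$ that have only finitely many terms in each half-plane $\re\alpha\le d$. It is an integral domain, as one sees from the terms with least $\re\alpha$. We will later substitute $q^\alpha=e^{-2\pi t\alpha}$. Accordingly, if $s$ is an operator with the single eigenvalue $\alpha$, we put $q^s=q^\alpha e^{-2\pi t(s-\alpha)}$. Define
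\[
Z(b)=\tr_UY(b,1)q^D\in\Lambda\qquad(b\in U),
\]
where the trace is taken on each weight space. Then $Z(\one)=\sum_\alpha(\dim U_\alpha)q^\alpha\ne0$. We do not need these series to converge.

Put $s_n=n-D$ for $n\in\ZZ$. For $h(s)=s$ or $h(s)=1$, let $\varphi_h(s)=h(s)/(1-q^s)$ and
\begin{equation}\label{eq:kernel}
P_h(z)=h(\partial_z)\frac{e^{-zD}}{1-e^z}
+\sum_{n\ge0}q^{s_n}\varphi_h(s_n)e^{s_nz}
+\sum_{n<0}\varphi_h(s_n)e^{s_nz}.
\end{equation}
On $U_\alpha$, a function of $s_n$ is defined by its Taylor expansion at $n-\alpha$.

For $h(s)=s$, the function $\varphi_h$ is regular at $s=0$, so \eqref{eq:kernel} is defined on all of $U$. We call it $P(z)$. For $h(s)=1$, we use \eqref{eq:kernel} only on $S$, and on $S\cap U_1$ we omit the term $n=1$ from the first sum. We call the result $Q(z)$. As Laurent series in $z$,
\begin{equation}\label{eq:poles}
P(z)=z^{-2}+O(1),\qquad Q(z)=-z^{-1}+O(1).
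\end{equation}

On a fixed $U_\alpha$, we expand the terms with $\re(n-\alpha)\neq0$ in geometric series. The sums then converge in $\Lambda$, and they converge absolutely for real $t>0$. At most one term remains. Its denominator is a power of $t$, or a power of $1-q^{s}$ with $s\ne0$ purely imaginary. Thus the Laurent coefficients of $P$ and $Q$ have entries in the fraction field of $\Lambda$, and they can be evaluated at all small $t>0$. We extend $Z$ linearly over this field.

The following identities are versions of Zhu's recursion formulas \cite{Zhu96,DLM00}.

\begin{lemma}\label{lem:ward}
For $a,b\in U$ and $y\in S$, the functional $Z$ vanishes on
\[
\rho(a,b)=\Res_zY[P(z)a,z]b\qquad\text{and}\qquad\rho'(y,b)=\Res_zY[Q(z)y,z]b .
\]
\end{lemma}

\begin{proof}
Fix $b$ and put $\theta_n(a)=\tr_Ua_{(n-1)}Y(b,1)q^D$. By \eqref{eq:ham}, $a_{(n-1)}q^D=q^D(q^{s_n}a)_{(n-1)}$. Cyclicity of the trace then gives
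\begin{equation}\label{eq:cyclic}
\tr_UY(b,1)a_{(n-1)}q^D=\theta_n(q^{s_n}a).
\end{equation}
The commutator formula can be written as $[a_{(n-1)},Y(b,1)]=Y\big(\Res_zY[e^{s_nz}a,z]b,\,1\big)$. Taking traces, we obtain
\begin{equation}\label{eq:theta}
\theta_n\big((1-q^{s_n})a\big)=Z\big(\Res_zY[e^{s_nz}a,z]b\big).
\end{equation}

Let $H(z)$ be the first term of \eqref{eq:kernel}. Then $e^{zD}H(z)$ is a rational function of $x=e^z$ with no finite pole outside $x=1$. Its expansions at $0$ and at $\infty$ are $\sum_{n\ge0}h(s_n)x^n$ and $-\sum_{n<0}h(s_n)x^n$. The Jacobi identity gives
\[
Y\big(\Res_zY[H(z)a,z]b,\,1\big)
=-\sum_{n<0}\big(h(s_n)a\big)_{(n-1)}Y(b,1)-\sum_{n\ge0}Y(b,1)\big(h(s_n)a\big)_{(n-1)},
\]
where the sums are finite between any two weight spaces. By \eqref{eq:cyclic},
\[
Z\big(\Res_zY[H(z)a,z]b\big)=-\sum_{n<0}\theta_n\big(h(s_n)a\big)-\sum_{n\ge0}\theta_n\big(q^{s_n}h(s_n)a\big).
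\]
Substitute $h(s_n)=(1-q^{s_n})\varphi_h(s_n)$ and apply \eqref{eq:theta}. The right side becomes the negative of the contribution of the two sums in \eqref{eq:kernel}. The term omitted from $Q$ causes no error, because $\theta_1$ vanishes on the $D$-stable space $S\cap U_1$.
\end{proof}

\subsection{The limit \texorpdfstring{$t\to0$}{t to 0}}

Now let $t>0$ be real, $q^s=e^{-2\pi ts}$ and $\tau=\mathrm{i}t$. We call a quantity \textbf{moderate} if it is $O(t^{-C})$ for some $C$ as $t\to0$.

\begin{lemma}\label{lem:poisson}
On each $U_{\le d}$, every Laurent coefficient of $P(z)-\tau^{-2}\kappa(z/\tau)$ is $O(e^{-1/t})$. Every Laurent coefficient of $P$ or $Q$ is moderate.
\end{lemma}

\begin{proof}
Let $\varphi(s)=s/(1-q^s)$ and $-2\pi t<\re z<0$. In this strip, $P(z)=\sum_{n\in\ZZ}\varphi(s_n)e^{s_nz}$. Expanding $\varphi$ in geometric series for $s>0$ and for $s<0$ gives
\[
\int_\RR\varphi(s)e^{sz}\,ds=\sum_{m\in\ZZ}\frac1{(z-2\pi tm)^2}=\tau^{-2}\kappa(z/\tau).
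\]
For real $\alpha$, Poisson summation now yields
\begin{equation}\label{eq:poisson}
\sum_{n\in\ZZ}\varphi(n-\alpha)e^{(n-\alpha)z}
=\sum_{k\in\ZZ}e^{2\pi\mathrm{i}k\alpha}\,\tau^{-2}\kappa\Big(\frac{z+2\pi\mathrm{i}k}{\tau}\Big).
\end{equation}
Both sides are holomorphic in $\alpha$ for $|\im\alpha|<1/t$, so \eqref{eq:poisson} holds in that region.

For $k\ne0$ and $|z|\le1$, the value of $\kappa$ in \eqref{eq:poisson} is $O(e^{-(2\pi|k|-1)/t})$. Hence, for small $t$, the sum over $k\neq0$ is holomorphic in $|z|\le1$ and is $O(e^{-1/t})$, uniformly for $\alpha$ in a compact set. By Cauchy's estimates, its Taylor coefficients in $z$ and $\alpha$ satisfy the same bound. This proves both assertions about $P$.

In the sums defining $Q$, the eigenvalues of $s_n$ lie in $\frac12\ZZ\setminus\{0\}$. So the coefficient of $z^j$ in the $n$-th term is bounded by $Ct^{-C}(1+|n|)^je^{-2\pi t|n|}$ for $0<t<1$, with $C$ independent of $n$. The sum of these bounds is moderate.
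\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonzero}]
Suppose that $O(U)=U$. Put $a\diamond b=\Res_z\kappa(z)Y[a,z]b$. By Lemma~\ref{lem:phi}, these elements span $U$.

The subspace $C_2(U)+S_{(-1)}U$ is graded. Choose $d\ge0$ so that it contains $U_\alpha$ whenever $\re\alpha>d$. Choose $d_1\ge d$ so that $U_{\le d}$ lies in the span of $U_{\le d_1}\diamond U_{\le d_1}$, and put $d'=2d_1+1$.

Fix homogeneous bases of $U$ and $S$. Consider the vectors $\rho(a,b)$ with $\re(\wt a+\wt b)+1\le d'$ and $\rho'(y,b)$ with $\re(\wt y+\wt b)\le d'$, where $a$, $b$ and $y$ are basis elements. There are finitely many of them. By \eqref{eq:poles},
\begin{equation}\label{eq:leading}
\rho(a,b)=a_{(-2)}b+\cdots,\qquad\rho'(y,b)=-y_{(-1)}b+\cdots,
\end{equation}
where the dots are terms whose weights are smaller by positive integers. Let $B_t\subseteq U_{\le d'}$ be the span of the values of these vectors at $t$. We claim that $B_t=U_{\le d'}$ for small $t$.

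First, the coefficients in \eqref{eq:leading} are moderate by Lemma~\ref{lem:poisson}. By the choice of $d$ and induction on the weight, there are linear maps of moderate norm
\[
\Pi_t\colon U_{\le d'}\longrightarrow U_{\le d}\qquad\text{with}\qquad v-\Pi_tv\in B_t\quad(v\in U_{\le d'}).
\]

Second, let $\sigma=\Phi^{-1}\tau^D\Phi$, using the principal logarithm of $\tau$. The operators $\sigma^{\pm1}$ preserve each $U_{\le r}$ and have moderate norm on it. By \eqref{eq:ham} and Lemma~\ref{lem:phi}, $\sigma Y[a,z]b=Y[\sigma a,\tau z]\sigma b$. Therefore
\[
\sigma(a\diamond b)=\tau\Res_z\tau^{-2}\kappa(z/\tau)Y[\sigma a,z]\sigma b .
\]
For $a,b\in U_{\le d_1}$, Lemma~\ref{lem:poisson} shows that the right side differs from $\tau\rho(\sigma a,\sigma b)\in B_t$ by $e^{-1/t}$ times a moderate vector of $U_{\le d'}$. Given $v\in U_{\le d}$, write $\sigma^{-1}v$ as a combination of fixed elements $a\diamond b$ with moderate coefficients, and apply $\sigma$. This produces linear maps of moderate norm
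\[
E_t\colon U_{\le d}\longrightarrow U_{\le d'}\qquad\text{with}\qquad v-e^{-1/t}E_tv\in B_t\quad(v\in U_{\le d}).
\]

It follows that $B_t$ contains the image of the endomorphism $1-e^{-1/t}\Pi_tE_t$ of $U_{\le d}$. This endomorphism is invertible for small $t$. So $B_t$ contains $U_{\le d}$, and the existence of $\Pi_t$ proves the claim.

Form the matrix whose columns are the chosen vectors $\rho$ and $\rho'$. By the claim, some minor of size $\dim U_{\le d'}$ is nonzero at a small $t$. Evaluation of absolutely convergent series is a ring homomorphism, so this minor is nonzero in the fraction field of $\Lambda$. The columns therefore span $U_{\le d'}$ over that field. Lemma~\ref{lem:ward} now gives $Z(\one)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\lambda$ be a Heisenberg point. By Proposition~\ref{prop:U} and Theorem~\ref{thm:nonzero}, $A(U_\lambda)\ne0$. By Proposition~\ref{prop:transfer}, $\lambda\in\Var A(V)$.
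\end{proof}

\section{The Quasi-lisse Case: Dimension and Rationality}\label{sec:ql}

\begin{proof}[Proof of Theorem~\ref{thm:ql}]
Since $X_V$ has finitely many symplectic leaves, the Poisson form is nondegenerate on a dense open subset of the smooth locus of $X_V$. At a point of this subset we have $e=0$, so it is a Heisenberg point. By Theorem~\ref{thm:local}, the closed set $\Var A(V)$ is dense in $X_V$, and hence equal to it. The Gelfand--Kirillov dimension of $A(V)$ is the Krull dimension of the finitely generated commutative algebra $\gr A(V)$.
\end{proof}

We will use the following standard fact twice. The algebra $A(V)$ is Noetherian and has countable dimension over $\CC$. Its Jacobson radical is therefore nil by Amitsur's theorem, and nilpotent by Levitzki's theorem.

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Condition (1) says that $\dim X_V=0$, and (2) says that $\dim\Var A(V)=0$. They are equivalent by Theorem~\ref{thm:ql}.

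Taking top levels is a bijection between irreducible $\NN$-gradable $V$-modules and simple $A(V)$-modules \cite{Zhu96,DLM98}. As $V$ is finitely strongly generated, such a module is ordinary exactly when its top level is finite-dimensional. Thus (2) implies (3).

Assume (3). A quasi-lisse vertex operator algebra has finitely many irreducible ordinary modules \c{}\cite{AK18}. So $A(V)$ has finitely many simple modules, all finite-dimensional, and its Jacobson radical has finite codimension. This radical is nilpotent and its powers are finitely generated, which gives (2).

Finally, the Zhu algebra of a rational vertex operator algebra is finite-dimensional \cite{DLM98}, and a rational $C_2$-cofinite vertex operator algebra of CFT type is regular \cite{ABD04}.
\end{proof}

\begin{corollary}
A quasi-lisse vertex operator algebra with commutative Zhu algebra is $C_2$-cofinite.
\end{corollary}

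\begin{proof}
The surjection $R_V\to\gr A(V)$ is Poisson \cite{DSK06,ALY14}. By Theorem~\ref{thm:ql}, the bracket of $X_V$ is zero. Every point is then a leaf, so $X_V$ is finite.
\end{proof}

\begin{remark}
When half-integer weights occur, it is essential to use the Ramond-twisted Zhu algebra. The $\beta\gamma$ system with generators of weight $\frac12$ has $X_V=\CC^2$. Its algebra $A(V)$ is the Weyl algebra, whereas its untwisted Zhu algebra is $\CC$.
\end{remark}

\section{The Affine Case: Jordan Classes and Wakimoto Realizations}\label{sec:affine}

Let $k\ne-h^\vee$, and let $V$ be a nonzero quotient of $V^k(\fg)$, with the Sugawara conformal vector. Identify $\fg^*$ with $\fg$ by the normalized invariant form $(\,,)$. Then $X_V$ is a closed cone in $\fg$, stable under the adjoint group $G$, and its symplectic leaves are the $G$-orbits. The algebra $A(V)$ is a quotient of the enveloping algebra of $\fg$, with its usual filtration \cite{FZ92}.

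Let $\lambda=\lambda_s+\lambda_n$ be the Jordan decomposition of $\lambda\in\fg$. Let $\fl$ be the centralizer of $\lambda_s$, and let $\fz$ be the center of $\fl$. The \textbf{Jordan class} of $\lambda$ is
\[
\mathcal{J}(\lambda)=G\cdot\{x+\lambda_n\mid x\in\fz,\ \fg^x=\fl\}.
\]
There are finitely many Jordan classes. They are irreducible and locally closed, and
\begin{equation}\label{eq:jordan}
\dim\mathcal{J}(\lambda)=\dim G\lambda+\dim\fz ;
\end{equation}
see \cite{BK79}.

Choose a parabolic subalgebra $\mathfrak{p}$ with Levi factor $\fl$. Let $N_-$ be the unipotent radical of the opposite parabolic subgroup, and put
\[
W=\mathcal{M}\otimes V^{k_\fl}(\fl).
\]
Here $\mathcal{M}$ is the $\beta\gamma$ system of the affine space $N_-$, and $k_\fl$ is $(k+h^\vee)(\,,)$ minus half the Killing form of $\fl$. The generalized Wakimoto realization \cite[Section~6.3]{Fre07} is a vertex algebra homomorphism $V^k(\fg)\to W$. On associated varieties it induces the moment map
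\[
\mu\colon X_W=T^*N_-\times\fl\cong N_-\times\mathfrak{p}\longrightarrow\fg,\qquad(u,x)\longmapsto\operatorname{Ad}(u)x .
\]

\begin{lemma}\label{lem:wakimoto}
Complete $V^k(\fg)$ at $\lambda$ and $W$ at $(1,\lambda)$, using the same integer $\ell$. The induced map between the completions is an isomorphism.
\end{lemma}

\begin{proof}
The operator $\operatorname{ad}\lambda$ is invertible on the Lie algebra of $N_-$. So the differential of $\mu$ at $(1,\lambda)$ is bijective, and hence so is the induced map on $F^1/F^2$.

The vertex algebra $W$ is freely generated by elements whose nonnegative products are linear combinations of these generators and $\one$. Subtract constants so that the generators lie in $\fm$. Define $\widetilde F^k$ like $F^k$, but using only modes of these generators. The proofs of Lemma~\ref{lem:filtration}(1) and (2) show that $\widetilde F^k$ is spanned by the PBW monomials of order at least $k$, and that $\widetilde F$ satisfies the product estimate. Since $\widetilde F^1=\fm$, this estimate gives $F=\widetilde F$. Thus $\gr_FW$ is the free differential algebra on $F^1/F^2$.

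By Lemma~\ref{lem:filtration}(3), $\gr_FV^k(\fg)$ is generated by $F^1/F^2$. Its map to $\gr_FW$ is therefore an isomorphism, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Let $\lambda\in X_V$, and choose $\ell$ for $V$. Lemma~\ref{lem:wakimoto} gives a continuous surjection $\wh W\to\wh V$ that respects all products.

For $x\in\fz$, let $J^x\in W$ be the corresponding current. Then $J^x_{(0)}=0$ on $W$. The Killing form of $\fl$ vanishes on $\fz$, so
\[
J^x_{(1)}J^{x'}=(k+h^\vee)(x,x')\one\qquad(x,x'\in\fz),
\]
and this form on $\fz$ is nondegenerate. The images of the $J^x$ in $\wh V$ have the same properties.

The derivation $J^x_{(1)}$ acts on $R_W$ as the constant vector field $(k+h^\vee)x$ on the factor $\fl$. As it is a mode, it preserves the kernel of $\wh W\to\wh V$. Consequently it preserves the kernel of $\wh{R_W}\to\wh{R_V}$. This kernel is a proper ideal, and it contains $f\circ\mu$ for every $f$ in the kernel of $\CC[\fg]\to R_V$. All derivatives of such an $f$ along $\fz$ therefore vanish at $\lambda$. So $\lambda+\fz\subseteq X_V$, and $\mathcal{J}(\lambda)\subseteq X_V$ by $G$-invariance. This proves the first assertion.

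Each irreducible component of $X_V$ is now the closure of a Jordan class. Let $\lambda$ be a point of this class at which $X_V$ is smooth. The Poisson form at $\lambda$ has rank $\dim G\lambda$, so $e=\dim\fz$ by \eqref{eq:jordan}. The currents attached to a basis of $\fz$ show that $\lambda$ is a Heisenberg point. Such points are dense in $X_V$, and Theorem~\ref{thm:local} gives $\Var A(V)=X_V$.
\end{proof}

\begin{corollary}
Let $k\ne-h^\vee$. A nonzero quotient $V$ of $V^k(\fg)$ is quasi-lisse if and only if it has finitely many irreducible highest weight modules.
\end{corollary}

\begin{proof}
A closed $G$-stable cone in $\fg$ has finitely many orbits exactly when it lies in the nilpotent cone $\mathcal{N}$. The irreducible highest weight $V$-modules correspond to the irreducible highest weight $\fg$-modules that factor through $A(V)$.

The forward implication is well known. If $X_V\subseteq\mathcal{N}$, then the center of the enveloping algebra has finite-dimensional image in $A(V)$, so only finitely many highest weights occur.

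Conversely, suppose that only finitely many occur. Every primitive ideal of the enveloping algebra is the annihilator of an irreducible highest weight module \cite{Duf77}. Hence $A(V)$ has finitely many primitive ideals, and some product of them is zero. Each has associated variety in $\mathcal{N}$, so $\Var A(V)\subseteq\mathcal{N}$. By Theorem~\ref{thm:affine}, $X_V\subseteq\mathcal{N}$.
\end{proof}

\end{document}
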